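\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\sH}{\mathsf H}
\newcommand{\fB}{\mathfrak B}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bM}{\mathbf M}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cs}{\operatorname{cs}}
\newcommand{\rot}{\operatorname{rot}}

\begin{document}
\title[Harmonic forms on monopole spaces]{$L^2$ harmonic forms on monopole spaces and S-duality for all simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

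\begin{abstract}
We determine the $L^2$ harmonic forms on the moduli spaces of Euclidean monopoles, for every compact simple gauge group, every regular mass and every magnetic charge. The answer is the one predicted by S-duality. There is exactly one form for each pair of magnetic and electric charges $(k\beta^\vee,n\beta)$, with $\beta$ a positive root and $k,n$ coprime, and there are no others. In particular, the neutral harmonic forms reproduce the root system of the Langlands dual group. The proof rests on a Hodge theorem for complexes which are stratified at infinity like a configuration space of points in $\R^3$ and are invariant, up to homotopy, under dilation. This theorem is proved by induction over the strata. A middle perversity filtration and a renormalization argument take the place of a parametrix, so that no asymptotic expansion of the metric is needed.
\end{abstract}

\maketitle

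\section{Introduction}

Let $G$ be a compact, simple, simply connected Lie group with maximal torus $T$, and let $\mu\in\ft$ be a regular element. It determines positive roots and simple coroots $\alpha_i^\vee$. For each nonzero $\gamma=\sum k_i\alpha_i^\vee$ with integers $k_i\ge0$, the moduli space $M_\gamma$ of framed monopoles on $\R^3$ of mass $\mu$ and magnetic charge $\gamma$ is a hyperk\"ahler manifold of dimension $4|\gamma|$, where $|\gamma|=\sum k_i$. An infinite cyclic cover of it splits as $\R^4\times Y_\gamma$, and $Y_\gamma$ is the \emph{strongly centred} moduli space.

The basic inner product turns $\gamma$ into a character of $T$, whose kernel $T_\gamma$ acts on $Y_\gamma$. The identity component of $T_\gamma$ acts trivially on the space $\cH^*(Y_\gamma)$ of complex $L^2$ harmonic forms. This space is therefore a sum of eigenspaces $\cH^*(Y_\gamma)_q$, where the \emph{electric charge} $q$ is a weight of $T$ proportional to $\gamma$, taken modulo $\Z\gamma$. The duality conjectured by Montonen and Olive \cite{MO}, in the form given to it by Sen \cite{Sen} and extended to higher rank in \cite{GL,LWY}, makes the following predictions:
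\begin{enumerate}
\item $\cH^*(Y_\gamma)$ is finite dimensional and lies in the middle degree;
\item it vanishes unless $\gamma$ is a multiple of a positive coroot;
\item $\bigoplus_\gamma\cH^*(Y_\gamma)_0$ has the same weights and multiplicities as the nilradical of a Borel subalgebra of the Langlands dual Lie algebra;
\item for $\gamma=k\beta^\vee$ there is one harmonic form of electric charge $n\beta$ for each $n$ prime to $k$, and there are no others.
\end{enumerate}

\emph{Our purpose is to prove these statements for every $G$, every regular $\mu$ and every $\gamma$. The main step is a Hodge theorem which computes $L^2$ cohomology from the local homology along the strata at infinity.}

\medskip
For $G=SU(2)$ the statements form Sen's conjecture. Sen found the harmonic form in charge two. Segal and Selby \cite{SS} produced the predicted forms in every charge from compactly supported cohomology. Hitchin \cite{Hi} proved vanishing outside the middle degree and settled charge two; see also \cite{HHM}. Fritzsch, Kottke and Singer \cite{FKS} announced a compactification of the moduli space carrying an iterated fibration structure in the sense of \cite{ALMP}, and deduced the coprime case from it. Granting that compactification, Kottke and Rochon \cite{KR} treated charge three.

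Our main concern is higher rank, where the problem changes in character. For $SU(3)$ and $\gamma=\alpha_1^\vee+\alpha_2^\vee$, the space $Y_\gamma$ is Taub--NUT space. It is contractible, yet it carries a harmonic form \cite{GL,LWY}. Thus ordinary cohomology does not even give existence. Gibbons \cite{Gi} wrote down a harmonic form for monopoles of distinct types ($k_i\le1$), where the metric is explicit. Outside type $A$, however, there are coroots with some $k_i\geq 2$. For related conjectures see \cite{MRV}.

The Hodge theory of Witt spaces, as developed in \cite{ALMP}, rests on three things:
\begin{itemize}
\item an induction over the strata, in which each stratum has a simpler model;
\item a topological condition which rules out borderline contributions from the links;
\item the invariance of the $L^2$ de Rham complex under suitable homotopy equivalences.
\end{itemize}
To carry this over to strata at infinity by a parametrix construction, one needs precise asymptotics of the metric at all depths. One must also deal with the fact that zero can lie in the continuous spectrum. We make homotopy invariance the starting point instead. The de Rham complex is replaced by a chain complex controlled over a configuration space, and its continuous spectrum is analysed by iterating a dilation. The role of the Witt condition is played by the fact that two points collide in $\R^3$ in codimension three.

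The paper has three parts. The first, Sections 2 and 3, contains no gauge theory. A \emph{self-similar complex} (Definition \ref{def:ss}) has locally constant homology along each stratum, can be transported along the strata, and is equivalent to its own dilation. We prove the following; Theorem \ref{thm:hodge} is the precise form.

\begin{theorem}
A self-similar complex is homotopy equivalent to a filtered complex whose graded pieces are chain complexes of flat orbifolds. Its reduced $\ell^2$ homology is finite dimensional, and is isomorphic to the sum of the zero-dimensional pieces. The Euler characteristic of this homology is determined by the local homology along the strata.
\end{theorem}

The second part, Sections 4 and 5, shows that $M_\gamma$ has bounded geometry, that its limits at infinity are products of moduli spaces of smaller charge, and that it has a bi-Lipschitz self-map which doubles the positions of the monopoles. The third part, Section 6, computes the Euler characteristic and gives our main result.

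\begin{theorem}\label{thm:main}
Let $G$ be compact, simple and simply connected, and let $\mu$ be regular. Then $\cH^i(Y_\gamma)_q$ is one-dimensional if
\[
i=2|\gamma|-2,\qquad(\gamma,q)=(k\beta^\vee,n\beta),\qquad\gcd(k,n)=1
\]
for a positive root $\beta$ and integers $k,n$. It is zero in all other cases.
\end{theorem}

All groups are treated at once, and the rank one case is not assumed. Several ingredients have earlier sources. Controlled chain complexes are used in index theory in \cite{HR}. Our filtration is modelled on the perverse filtration of \cite{BBD}. The gluing and compactness arguments follow Taubes \cite{Ta} and \cite[Chapter 3]{AH}; for finer asymptotics in rank one see \cite{Bi}. Localization with respect to $T$ was used to count dyons in \cite{SY}, and the exchange argument in Lemma \ref{lem:char} is of the kind introduced in \cite{FR}.

\section{Controlled complexes over configuration spaces}

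In this section we introduce local homology along a stratum. We then show that a complex with locally constant local homology is assembled from flat pieces, in a canonical order.

\subsection{Strata and local homology}
Let $I$ be a finite set with coloured elements, and let $W$ be the group of colour-preserving permutations. Put
\[
V=(\R^3)^I/\R^3,\qquad Z=V/W.
\]
A partition $a$ of $I$ determines the subspace $V_a$ of configurations which are constant on its blocks, and the lattice $\Lambda_a\subset V_a$ of integer configurations. Let $W_a$ be the subgroup preserving every block, and $N_a=\operatorname{Stab}_W(a)/W_a$. We write $a\le b$ if $a$ refines $b$, so that $V_a\supset V_b$. The partition with one block is denoted by $0$; thus $V_0=\{0\}$.

For $v\in V_a$ let $s(v)$ be the least distance, in the sup norm, between two different blocks, with $s=\infty$ if $a=0$. We call $v$ \emph{far} if $s(v)$ is sufficiently large. Near a far point, $Z$ is isometric to $V/W_a$.

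The hyperplanes $x_i^\nu-x_j^\nu\in\Z$, $\nu=1,2,3$, cut $V$ into cells, each a product of three simplices. Each $V_a$ is a subcomplex with vertex set $\Lambda_a$. For integers $R>0$, the subcomplex $\{s\ge R\}$ is homotopy equivalent, by scaling, to a configuration space of $\R^3$. Hence it is connected and simply connected.

We consider complex vector spaces with bases in which every basis vector has a location in $Z$, with boundedly many in each unit ball. A linear map is \emph{controlled} if its matrix entries take finitely many values, and vanish unless the two locations are within a fixed distance. Maps controlled over $x\mapsto2x$ or $x\mapsto x/2$ are defined in the same way. A \emph{controlled complex} is a chain complex of finite length with controlled differential.

These complexes form a triangulated homotopy category, whose morphisms we denote by $[E,F]$. Controlled maps are bounded on $\ell^2$, so the reduced $\ell^2$ homology $\overline H_*(E)$ is a homotopy invariant. A linear problem about chains in a ball of given radius belongs to a finite list. Whenever we solve such problems at many points, we use one solution for each member of the list, so that the result is again controlled.

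A \emph{field} along $a$ assigns to each $v\in\Lambda_a$ a chain of $E$ located within a fixed distance of $[v]\in Z$, with finitely many coefficient values in all. Two fields are identified if they agree at far points. The homology of the complex of fields is the \emph{local homology} $L^a_*(E)$. It is a module over the ring $A_a$ of finite-valued functions on $\Lambda_a$, identified in the same way, and it has a compatible action of $\Lambda_a\rtimes N_a$. Elements fixed by $\Lambda_a$ are called \emph{flat}.

We say that $E$ is \emph{locally acyclic} in degree $n$ if, for each $R$, there is $R'$ such that every $n$-cycle in a ball of radius $R$ bounds in the concentric ball of radius $R'$.

\begin{lemma}\label{lem:acyclic}
\textup{(1)} $E$ is locally acyclic in degree $n$ if and only if $L^a_n(E)=0$ for all $a$.

\textup{(2)} If $E$ is locally acyclic in degrees $<n$, and $F$ in degrees $\ge n$, then $[E,F]=0$. In particular, a complex with no local homology is contractible.
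\end{lemma}

\begin{proof}
(1) One implication is clear. For the other, suppose that there are cycles in balls $B(z_l,R)$ which do not bound in $B(z_l,l)$. We may take them from a finite list. Along a subsequence, $z_l$ is at bounded distance from $[v_l]$, where $v_l\in\Lambda_a$ for a fixed $a$ and $s(v_l)\to\infty$. The cycles then give a nonzero element of $L^a_n(E)$.

(2) By filling cycles one degree at a time, construct $h$ on $E$ with $\partial h+h\partial=1$ in degrees $<n$. A chain map $f$ is homotopic to $f(1-\partial h-h\partial)$, which vanishes in those degrees. A null-homotopy of this map is constructed in the same way, by filling cycles of degree $\ge n$ in $F$.
\end{proof}

Call a module \emph{standard} if it has the form $A_a\otimes U$, with $U$ a finite dimensional representation of $N_a$. Since the far region is connected, the flat elements are $1\otimes U$, and morphisms of standard modules are constant intertwiners. By \cite[\S1.2]{Ri}, the finite iterated extensions of standard modules are therefore closed under kernels, cokernels and extensions, and have a well defined length. We call $E$ \emph{constructible} if every $L^a_n(E)$ is such an extension. This property is preserved by mapping cones.

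\subsection{Channels}
Let $U$ be a finite dimensional representation of $N_a$, placed in degree $n$, and let $C(V_a)$ be the cellular chain complex. The associated \emph{channel} and its \emph{level} are
\[
K(a,U)=(C(V_a)\otimes U)^{N_a},\qquad p=n+\tfrac12\dim V_a\in\tfrac12\Z.
\]
Extend $U$ to a $W$-equivariant family $U_{a'}$ over the orbit of $a$. Since each $V_{a'}$ is contractible,
\begin{equation}\label{eq:stalk}
L^b_*(K(a,U))=A_b\otimes\Big(\bigoplus_{a'\in Wa,\ a'\le b}U_{a'}\Big)^{W_b},
\end{equation}
concentrated in degree $n$.

We also need truncated channels. Let $\mathcal C$ be an $N_a$-invariant set of partitions $c>a$. Let $|x|_c$ be the largest distance between two points of $x$ in the same block of $c$. Replacing $V_a$ by the subcomplex where $|x|_c\ge R$ for all $c\in\mathcal C$ gives a subcomplex $K'\subset K=K(a,U)$. Near a far point of $V_b$ only the conditions with $c\le b$ matter. They define a set which is invariant under translation by $V_b$ and is a deformation retract of $V_a\setminus\bigcup_{c\le b}V_c$. Hence $K'$ and $K/K'$ are constructible. Moreover $K/K'$ is locally acyclic in degrees less than $n+\min_c\operatorname{codim}_{V_a}V_c$.

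\begin{lemma}\label{lem:hom}
Let $E=K(a,U)$ and $F=K(b,U')$ have levels $p$ and $p'$.

\textup{(1)} If $b\notin Wa$ and $p'<p+\frac32$, then $[E,F]=0$.

\textup{(2)} If $b=a$, then $[E,F]=0$ for $p'<p$, and $[E,F]=\operatorname{Hom}_{N_a}(U,U')$ for $p'=p$.
\end{lemma}

\begin{proof}
Let $n,n'$ be the degrees of $U,U'$, and put $d=\dim V_a-\dim V_b\in3\Z$.

(1) The hypothesis reads $n'<n+(3+d)/2$. If $V_a\subset wV_b$ for some $w\in W$, then $d\le-3$. So $n'<n$, and Lemma \ref{lem:acyclic} applies. Otherwise the subspaces $V_a\cap wV_b$ have codimension at least $\max(3,d)$ in $V_a$. A controlled map $E\to F$ vanishes on cells at a large distance from them, so it factors through a quotient $E/K'$ as above. Since $(3+d)/2\le\max(3,d)$, Lemma \ref{lem:acyclic} applies to this quotient.

(2) The case $n'<n$ follows from Lemma \ref{lem:acyclic}. If $n'=n$, a chain map $f$ induces an intertwiner $\phi$ on $L^a_n$. Then $f-1\otimes\phi$ sends each far vertex to a cycle which bounds nearby. The same holds for every vertex, because every vertex is at bounded distance from a far one. The null-homotopy extends to the higher cells since $F$ is locally acyclic in degrees $>n$.
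\end{proof}

\subsection{The filtration by levels}

\begin{proposition}\label{prop:filtration}
\textup{(1)} A constructible complex is homotopy equivalent to a finite direct sum of channels with differential $\partial+e$, where $e$ is controlled, strictly triangular, and does not lower the level.

\textup{(2)} A chain map between two such complexes is homotopic to a filtered one, that is, one which does not lower the level. Homotopic filtered maps are related by a filtered homotopy.
\end{proposition}

\begin{proof}
We first show that a constructible $E$ is an iterated extension of channels. Define its support to be the union of the $V_a$ with $L^a(E)\ne0$, and let $V_a$ be maximal among them. We argue by induction on the support, and then on the length of $L^a(E)$. If the support is empty, $E$ is contractible.

Let $n$ be the top degree of $L^a(E)$, and choose a nonzero standard submodule $A_a\otimes U\subset L^a_n(E)$. Representing fields give a cycle $z(v,u)$ for each far vertex $v$, linear in $u\in U$. By flatness, the difference of the cycles at the two ends of a far edge bounds nearby. The obstructions on higher cells lie in $L^a_{>n}(E)=0$. After shrinking the far region finitely many times, we obtain a chain map $K'\to E$, where $K'$ is the part of $K(a,U)$ over $\{s\ge R\}$. Up to a scalar, it induces the chosen inclusion on $L^a$. Its cone has no larger support and has shorter $L^a$, while $K(a,U)/K'$ has smaller support. The claim follows.

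Now express $E$ as an iterated extension of channels with irreducible $U$, using as few as possible. Suppose that two consecutive ones, a subobject $F'$ and a quotient $F$, satisfy $p(F')<p(F)$. By Lemma \ref{lem:hom}, the connecting map $F\to F'[1]$ is zero or an isomorphism. An isomorphism would allow us to delete both. So the map is zero, and we may exchange them. Finitely many exchanges prove (1).

For (2), the complex of all controlled maps modulo filtered maps is an iterated extension of complexes $\operatorname{Hom}(F,F')$ with $p(F')<p(F)$. By Lemma \ref{lem:hom} these have no cohomology in degrees $0$ and $-1$.
\end{proof}

\section{A Hodge theorem for self-similar complexes}

The off-diagonal terms in Proposition \ref{prop:filtration} need not be small, and the channels need not have a spectral gap. We now show that a dilation symmetry nevertheless makes those terms invisible to reduced $\ell^2$ homology.

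\subsection{Statement}
A \emph{family of local maps} along $a$ consists of chain maps $g_{v,v'}$, one for each pair of far points of $\Lambda_a$. The map $g_{v,v'}$ is defined on a ball about $[v]$ whose radius tends to infinity with $\min(s(v),s(v'))$. It is controlled over the translation by $v'-v$, with the same distance bound and the same finite set of entries for all pairs. Homotopies of families are understood in the same sense.

A chain map $\Psi$ controlled over $x\mapsto x/2$ acts on fields by $(\Psi z)(v)=\Psi(z(2v))$. This action preserves flat classes.

\begin{definition}\label{def:ss}
A controlled complex $B$ is self-similar if the following hold.
\begin{enumerate}
\item[(S1)] For every $a$ and $n$, the module $L^a_n(B)$ is standard, say $A_a\otimes\sH^a_n$.
\item[(S2)] For every $a\neq0$ there is a family of local maps of $B$ with $g_{v,v}\simeq1$ and $g_{v,v'}\simeq g_{v,v'+u}$ for each $u\in\Lambda_a$.
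\item[(S3)] There is a homotopy equivalence $\Psi:B\to B$, controlled over $x\mapsto x/2$, whose eigenvalues on every $\sH^a$ have modulus one.
\end{enumerate}
\end{definition}

For a graded representation we write $\chi$ for the alternating sum of its terms.

\begin{theorem}\label{thm:hodge}
Let $B$ be self-similar. There is a $W$-equivariant family of finite dimensional graded representations $U_a$ of the groups $N_a$ with these properties.
\begin{enumerate}
\item $B$ is homotopy equivalent to $\bigoplus_{a\bmod W}K(a,U_a)$ with a differential $D=\partial+e$, where $e$ strictly raises the level.
\item $\overline H_*(B)\cong U_0$ as graded vector spaces.
\item $\chi(\sH^b)=\chi\big((\bigoplus_{a\le b}U_a)^{W_b}\big)$ as virtual representations of $N_b$.
\end{enumerate}
\end{theorem}

Part (3) follows from (1) and \eqref{eq:stalk}. The other parts occupy the next three subsections.

\subsection{Splitting each level}
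Apply Proposition \ref{prop:filtration}. By Lemma \ref{lem:hom}(1), there are no extensions between channels of equal level over different orbits of partitions. The graded piece of level $p$ is therefore equivalent to a sum $\bigoplus_aE_{a,p}$, where $E=E_{a,p}$ is an iterated extension of channels over $a$, all in the same degree $n$. We must show that $E$ is a channel. This is clear if $a=0$.

The proof of Proposition \ref{prop:filtration}(2) also applies to families of local maps. Indeed, it uses only the null-homotopies of Lemma \ref{lem:acyclic}(2), and their value on a basis vector depends only on data within a bounded distance of it. Thus (S2) induces a family $g_{v,v'}$ on $E$ with the same two properties.

The module $L^a_n(E)$ is free over $A_a$; let the fields $z_1,\dots,z_m$ represent a basis. Fix a far point $v_0$. The fields $v\mapsto g_{v_0,v}z_i(v_0)$ are flat on a connected far region containing $v_0$. They give a basis of local homology at $v_0$, and hence throughout that region. So $L^a_n(E)=A_a\otimes U$ is standard.

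Let $z(v,u)$ be cycles representing the flat classes. If the vertex $v$ is not far, define $z(v,u)$ using a far vertex at bounded distance. Two far vertices at bounded distance are joined by a path of bounded length in the far region, since $C(V_a,\{s\ge R\})$ is locally acyclic in degree one. Hence the differences of $z$ along all edges bound nearby. As $E$ is locally acyclic in degrees $>n$, we get a chain map $K(a,U)\to E$ which is an isomorphism on $L^a$.

Its cone is an iterated extension of channels over $a$. Sort them as in Proposition \ref{prop:filtration}. The connecting maps on $L^a$ then vanish, since they lower the degree and cannot lower the level. The cone has $L^a=0$, so no channels remain. This proves Theorem \ref{thm:hodge}(1). We denote the resulting complex by $(K,D)$.

\subsection{The action of dilation}
We need explicit dilations of $C(V_a)$, with sharp bounds. Put $N=\dim V_a$. Let $\omega_\tau$ be the Whitney form of the cell $\tau$, that is, the product of the Whitney forms of its three factors. Choose an $N_a$-invariant, finitely supported probability measure $\nu$ on $\Lambda_a$ which is equidistributed modulo $2\Lambda_a$. Define equivariant chain maps
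\[
\Psi_0\sigma=\sum_\tau\Big(\int_{\sigma/2}\omega_\tau\Big)\tau,\qquad
S_0\sigma=\sum_u\nu(u)\,(2\sigma+u),
\]
where $2\sigma+u$ is regarded as a sum of cells. They induce inverse homotopy equivalences of each channel, by Lemma \ref{lem:hom}(2).

The spaces of Whitney forms are nested under subdivision. So $\Psi_0^j$ is given by the same formula with $2^{-j}\sigma$ in place of $\sigma/2$. On $m$-cells its entries are $O(2^{-jm})$, with $O(1)$ nonzero entries per column and $O(2^{jN})$ per row.

Similarly $S_0^j\sigma=\sum\nu_j(u)(2^j\sigma+u)$. Here $\nu_j$ is supported in a ball of radius $O(2^j)$ and is equidistributed modulo $2^j\Lambda_a$, so $\nu_j\le2^{-jN}$. The entries of $S_0^j$ are thus $O(2^{j(m-N)})$, with $O(2^{jN})$ per column and $O(1)$ per row. On a channel of level $p$, in total degree $i$, we have $N/2-m=p-i$, and Schur's test gives
\begin{equation}\label{eq:norms}
\|\Psi_0^j\|\le C2^{j(p-i)},\qquad\|S_0^j\|\le C2^{j(i-p)}.
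\end{equation}
The operator $t=2^{i-p}\Psi_0$ on $\ell^2K$ therefore has bounded powers. Since $\|t^j\sigma\|=O(2^{-jN/2})$, these powers converge strongly to the projection $\Pi$ onto the summand $U_0$.

Transfer $\Psi$ to $K$, and let $S$ be a homotopy inverse. Composition with $S_0$ or $\Psi_0$ shows that Lemma \ref{lem:hom} holds for maps over dilations, and hence so does Proposition \ref{prop:filtration}(2). After homotopies we may assume that
\[
\Psi=\Psi_0J+\Psi',\qquad S=S_0J^{-1}+S',\qquad\Psi S=1+Dh+hD.
\]
Here $J$ is a sum of graded automorphisms $J_a$ of the $U_a$, the maps $\Psi'$ and $S'$ strictly raise the level, and $h$ is filtered.

We claim that all eigenvalues of $J$ have modulus one. Consider the spectral sequence of the level filtration, converging to $\sH^b$, with first page given by \eqref{eq:stalk}. The part $U_b$ lies on the line $p-n=\frac12\dim V_b$, and the parts with $a<b$ have larger $p-n$. Every differential increases $p-n$. Thus each eigenvalue of $J_b$ occurs in $\sH^b$ or in some $J_a$ with $a<b$. The claim follows from (S3) by induction. In particular $\|J^{\pm j}\|$ grows at most polynomially.

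\subsection{Renormalization}
Put $\Theta=2^{p-i}J$. Distinct levels differ by at least $\frac12$, so in operator norm
\begin{equation}\label{eq:rg}
\begin{gathered}
\Theta^{-j-1}\Psi\Theta^j=t+O(2^{-j/4}),\qquad
\Theta^{-j}S\Theta^{j+1}=2^{p-i}S_0+O(2^{-j/4}),\\
D_j:=\Theta^{-j}D\Theta^j=2^{-j}\big(\partial+O(2^{-j/4})\big).
\end{gathered}
\end{equation}
The errors are summable. By \eqref{eq:norms}, the products
\[
\Theta^{-j}\Psi^{j-k}\Theta^k\quad\text{and}\quad\Theta^{-k}S^{j-k}\Theta^j,\qquad0\le k\le j,
\]
are uniformly bounded, and the first differs from $t^{j-k}$ by $O(2^{-k/4})$. Consequently the strong limit
\[
\alpha=\lim_{j\to\infty}\Theta^{-j}\Psi^j:\ \ell^2K\longrightarrow U_0
\]
exists. It satisfies $\alpha\Psi=\Theta\alpha$, and $\Theta^{-k}\alpha\Theta^k\to\Pi$ in norm. Since $\Theta^{-j}\Psi^jD=D_j\Theta^{-j}\Psi^j$, we have $\alpha D=0$. So $\alpha$ induces a map $\overline H_*(K)\to U_0$.

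\emph{Injectivity.} A cycle $u$ is homologous to $S^j\Psi^ju=(S^j\Theta^j)(\Theta^{-j}\Psi^ju)$. If $\alpha u=0$, this tends to zero in norm. Hence $u$ is a limit of boundaries.

\emph{Surjectivity.} Let $y\in U_0$. Since $\partial y=0$, we have $\|D_jy\|=O(2^{-5j/4})$. The chains $u_j=S^j\Theta^jy$ are bounded, and $Du_j=S^j\Theta^jD_jy\to0$. Thus a weak limit $u$ of a subsequence is a cycle. The operator $\sum_{l<j}\Psi^lhS^l$ is a homotopy between $\Psi^jS^j$ and $1$. Therefore
\[
\alpha u_j=\Theta^{-j}\alpha\Theta^jy+\sum_{k=1}^j(\Theta^{-k}\alpha\Theta^k)(\Theta^{-k}h\Theta^k)(\Theta^{-k}S^{j-k}\Theta^j)D_jy.
\]
As $h$ is filtered and has degree one, $\|\Theta^{-k}h\Theta^k\|=O(2^{9k/8})$. So the sum is $O(2^{-j/8})$, and $\alpha u=y$. This completes the proof of Theorem \ref{thm:hodge}. \qed

\subsection{The index}
Record the number of elements of $I$ of each colour in a vector $\gamma$. For $r\mid\gamma$, let $a_r$ be a partition into $r$ blocks of type $\gamma/r$. It is unique up to $W$, and $N_{a_r}$ is the symmetric group $\mathfrak S_r$.

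\begin{corollary}\label{cor:index}
Suppose that, for every $b$, the character of $\chi(\sH^b)$ vanishes on elements which do not permute the blocks transitively. Let $t_r$ be the trace of an $r$-cycle on $\chi(\sH^{a_r})$. Then
\[
\sum_i(-1)^i\dim\overline H_i(B)=\sum_{r\mid\gamma}\operatorname{Mob}(r)\,\frac{t_r}{r},
\]
where $\operatorname{Mob}$ is the M\"obius function.
\end{corollary}

\begin{proof}
Theorem \ref{thm:hodge}(3) is a unitriangular linear relation between two families of class functions. It preserves the subspace of families supported on transitive elements, because a permutation which is transitive on the blocks of $a\le b$ is transitive on those of $b$. Its inverse preserves this subspace too. So the characters of the $\chi(U_a)$ are supported on transitive elements.

Let $s_m$ be the trace of an $m$-cycle on $\chi(U_{a_m})$. If $r\mid m$, the contribution of $U_{a_m}$ to $\chi(\sH^{a_r})$ is its space of invariants under $(\mathfrak S_{m/r})^r$. In the coset of this group lying over an $r$-cycle, the proportion of $m$-cycles is $r/m$. Hence $t_r/r=\sum_{r\mid m\mid\gamma}s_m/m$. M\"obius inversion gives $s_1$, which is the required number.
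\end{proof}

\section{Monopoles and uniform estimates}

\subsection{The moduli spaces}
We normalize the invariant inner product so that short coroots have squared length $2$, with $\exp(2\pi\beta^\vee)=1$. A configuration $c=(A,\Phi)$ on $\R^3$ is regarded as a translation-invariant connection on $\R^3\times\R$, with covariant derivative $\nabla_c=(\nabla_A,\operatorname{ad}\Phi)$ and curvature $\F_c$. It is a \emph{monopole} if $\fB(c)=F_A-*\nabla_A\Phi$ vanishes. We write
\[
\fB(c+b)=\fB(c)+d_c^+b+Q(b),\qquad D_c=(d_c^+,d_c^*),
\]
where $Q$ is pointwise quadratic. The $H^1$ norm is $(\|b\|_2^2+\|\nabla_cb\|_2^2)^{1/2}$.

The Dirac monopole of charge $\gamma$ is the $T$-monopole on $\R^3\setminus0$ with Higgs field $\mu-\gamma/(2|x|)$. Let $c_\gamma$ be a smooth configuration which agrees with it outside a ball, and view $G$ as a matrix group. Then $M_\gamma$ is the set of monopoles in $c_\gamma+H^1$ modulo
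\[
\cG=\{g:\ g-1\in L^6,\ \nabla_{c_\gamma}g\in H^1\}.
\]
Any gauge transformation relating two such monopoles is asymptotic to a constant in $T$. So $T$ acts on $M_\gamma$, and the quotient is the unframed moduli space. The energy $\|\nabla_A\Phi\|_2^2$ equals $2\pi\langle\mu,\gamma\rangle$.

We use the following known results.
\begin{enumerate}
\item[(F1)] $M_\gamma$ is a manifold of dimension $4|\gamma|$. Its tangent space at $c$ is the $L^2$ kernel of $D_c$, and the $L^2$ metric is hyperk\"ahler \cite{We,AH,Me}.
\item[(F2)] $M_\gamma$ is homeomorphic to the variety of based rational maps of degree $\gamma$ from $\mathbb P^1$ to $G/T$ \cite{Ja}. It is therefore nonempty exactly when all $k_i\ge0$, and it is then connected and of finite homotopy type \cite{FM}.
\item[(F3)] For $SU(2)$ and $k\geq1$, the circle acts freely on $M_k$, and $M_k/(\R^3\times U(1))$ has Euler characteristic one \cite{SS}.
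\item[(F4)] If the K\"ahler form of a complete K\"ahler manifold has a primitive of at most linear growth, then all $L^2$ harmonic forms lie in the middle degree \cite{Hi}.
\item[(F5)] A manifold of bounded geometry has a uniformly bi-Lipschitz triangulation \cite{Bo}. The reduced $\ell^2$ cohomology of this triangulation is naturally isomorphic to the space of $L^2$ harmonic forms \cite{Do,GKS}.
\end{enumerate}

We also recall the symmetries. Contracting $\F_c$ with the four constant vector fields on $\R^3\times\R$ gives four parallel vector fields on $M_\gamma$. They generate the translations and the action of $\exp(\R\mu)$. The last is dual to a multiple of the closed form $(4\pi^2)^{-1}\int\langle\dot A\wedge F_A\rangle$, whose periods are instanton numbers. Integrating this form gives the Chern--Simons phase
\[
\cs:M_\gamma\to U(1),
\]
on which $T$ acts by the character $\exp\xi\mapsto e^{i\langle\gamma,\xi\rangle}$. By definition $Y_\gamma=\cs^{-1}(1)/\R^3$. The cover of $M_\gamma$ defined by $\cs$ is isometric to $\R^4\times Y_\gamma$. If only short simple roots occur in $\gamma$, then $Y_\gamma$ has several isometric components.

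Rotations lift to an action of $SU(2)$ on the Dirac bundle, and hence on $M_\gamma$. This action rotates the three K\"ahler forms. It commutes with $T$, and it preserves $\cs$ because $SU(2)$ has no nontrivial characters. The rotation $\rot_{2\pi}$ acts as $\exp(\pi\gamma)\in T$.

\subsection{Bounded geometry}
Let $\dot H_c$ be the completion of $C_c^\infty$ in the norm $\|\nabla_c\cdot\|_2$. By the Kato and Sobolev inequalities, $\dot H_c\subset L^6$ and $H^1\subset L^2\cap L^6$, with constants independent of $c$. Put $\cE_c=\dot H_c^*\cap L^2$, which contains $L^{6/5}\cap L^2$.

\begin{lemma}\label{lem:charts}
Given a bound on $\|\F_c\|_2$, there are $\delta,C>0$ such that the following hold.
\begin{enumerate}
\item If $\|\fB(c)\|_{L^{6/5}\cap L^2}\le\delta$, then $P_c=D_c^*(D_cD_c^*)^{-1}:\cE_c\to H^1$ has norm at most $C$. The equation $b=-P_c(\fB(c)+Q(b))$ has a unique small solution, $\|b\|_{H^1}\le C\|\fB(c)\|_{\cE_c}$, and $c+b$ is a monopole.
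\item Let $c$ be a monopole. For $u\in\ker D_c$ with $\|u\|_2<\delta$, let $\kappa_c(u)$ be the small solution of $\kappa=u-P_cQ(\kappa)$. Then $u\mapsto[c+\kappa_c(u)]$ is a chart of $M_\gamma$ in which the metric, its inverse and all their derivatives are bounded independently of $c$.
\item If $c$ and $c+b$ are monopoles and $\|b\|_{H^1}\le\delta/C$, then $[c+b]=[c+\kappa_c(u)]$ with $\|u\|_2\le C\|b\|_{H^1}$.
\end{enumerate}
In particular $M_\gamma$ and $Y_\gamma$ are complete and have bounded geometry.
\end{lemma}

\begin{proof}
The operator $D_cD_c^*$ is $\nabla_c^*\nabla_c$ plus multiplication by $\fB(c)$, which is small in $L^{3/2}$. It is therefore uniformly invertible from $\dot H_c$ to $\dot H_c^*$. The Weitzenb\"ock formula for $D_c^*D_c$ and the bound
\[
\int|\F_c||b|^2\le C\|\F_c\|_2\|b\|_2^{1/2}\|\nabla_cb\|_2^{3/2}
\]
give
\begin{equation}\label{eq:garding}
\|b\|_{H^1}\le C(\|D_cb\|_2+\|b\|_2).
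\end{equation}
This bounds $P_c$. Since $Q$ is a bounded quadratic map $H^1\to L^{6/5}\cap L^2$, both fixed point problems are uniform contractions.

Let $X=\{\xi\in\dot H_c:\nabla_c\xi\in H^1\}$. It embeds uniformly in $L^\infty$ and acts boundedly on $H^1$ by multiplication. For a monopole $c$, \eqref{eq:garding} shows that the $L^2$-orthogonal splitting $H^1=d_cX\oplus\ker d_c^*$ has uniformly bounded projections. The inverse function theorem for $(\xi,b')\mapsto e^\xi\cdot(c+b')$ puts any nearby configuration in Coulomb gauge. For a monopole $c+b'$ in this gauge, $b'+P_cQ(b')\in\ker D_c$. This proves (3).

Suppose that $g\cdot(c+b)=c+b'$, with $g\in\cG$ and with $b,b'$ small and in Coulomb gauge. Then $w=g-1$ satisfies $\nabla_cw=b-b'+wb-b'w$. Pairing with $\nabla_cw$ gives
\[
\|\nabla_cw\|_2^2\le C(\|b\|_3+\|b'\|_3)\|\nabla_cw\|_2^2,
\]
so $w=0$. Thus the chart is injective. The metric in it is obtained by projecting $d\kappa_c$ orthogonally to the range of $d_{c+\kappa}:\dot H_c\to L^2$. This operator is a small perturbation of an isometry and is affine in $\kappa$, which gives the bounds in (2).
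\end{proof}

\subsection{Clusters}
Fix a small $\varepsilon>0$. The \emph{core} of a monopole is the set where
\[
u_c(x)=\int\frac{|\F_c(y)|^2}{|x-y|}\,dy\ \ge\ \varepsilon.
\]
We often argue with sequences. A bound which holds along a subsequence of every sequence holds uniformly.

\begin{lemma}\label{lem:cluster}
Every sequence $c_n$ in $M_\gamma$ has a subsequence for which there are mutually diverging points $x_1^n,\dots,x_r^n$ and nonzero charges $\gamma_j\geq0$, with $\sum\gamma_j=\gamma$, as follows. Put $\rho=1+\min_j|x-x_j^n|$.
\begin{enumerate}
\item The translates of $c_n$ by $-x_j^n$ converge smoothly on compact sets, modulo gauge, to a monopole of mass $\mu$ and charge $\gamma_j$.
\item The core lies in $\{\rho<R_0\}$. Outside this set $\Phi$ is close to the adjoint orbit of $\mu$, and $[\Phi,\nabla_A\Phi]$ and its derivatives decay exponentially in $\rho$.
\item On $\{\rho\ge R_0\}$, in a suitable gauge, $c_n$ differs from the abelian monopole with Higgs field $\mu-\sum\gamma_j/(2|x-x_j^n|)$ by a term whose $l$-th derivative is $O(\rho^{-2-l})$.
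\end{enumerate}
The constants do not depend on $n$. We call such a sequence clustered.
\end{lemma}

\begin{proof}
The maximum principle gives $|\Phi|\le|\mu|$. We have $\Delta|\F|\ge-C|\F|^2$, with $\Delta=\sum\partial_i^2$, and $\F$ is bounded in $L^2$. In dimension three, Moser iteration and elliptic regularity then bound each derivative of $\F$ on a unit ball by a multiple of $\|\F\|_{L^2}$ on the doubled ball.

For an invariant polynomial $\mathrm p$ we have $|\Delta\mathrm p(\Phi)|\le C|\F|^2$, and hence $|\mathrm p(\Phi)-\mathrm p(\mu)|\le Cu_c$. So outside the core, $\Phi$ is near the orbit of $\mu$, and $\F$ and $\nabla\F$ are small. The function $u_c$ is uniformly Lipschitz and is bounded in weak $L^3$. The core is therefore covered by boundedly many unit balls. After passing to a subsequence, it lies within bounded distance of mutually diverging core points $x_j^n$. Uhlenbeck's theorem gives limits at these points.

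Put $\zeta=[\Phi,\nabla_A\Phi]$. Outside the core, $|\zeta|$ is comparable to the length of the component of $\F$ orthogonal to the centralizer of $\Phi$. By the Bochner formula, $\nabla_c^*\nabla_c\zeta$ is a sum of terms $[\Phi,[\F,\F]]$ and $[\F,\nabla\F]$. The centralizer is abelian, so these are bounded by $C(|\F|+|\nabla\F|)(|\zeta|+|\nabla\zeta|)$. Also $|[\Phi,\zeta]|\ge C^{-1}|\zeta|$. For small $\varepsilon$ it follows that $\Delta|\zeta|^2\ge C^{-1}|\zeta|^2$. Comparison with $\sum_je^{-\lambda|x-x_j^n|}$, for small $\lambda>0$, gives exponential decay. The decay of the derivatives follows by interpolation.

On the exterior region, $\Phi$ reduces the bundle to $T$. The induced abelian configuration differs from $c_n$ by an exponentially decaying term. Its fluxes about the points $x_j^n$ are bounded, so we may assume that they are constants $2\pi\gamma_j$; they sum to $2\pi\gamma$. The $T$-bundle is then isomorphic to that of the abelian monopole in (3). Choose the isomorphism so that the difference of the two configurations has bounded derivatives on a fixed shell about each $x_j^n$, and cut this difference off on the shells.

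We obtain a $\ft$-valued pair $(\eta,\psi)$ on $\R^3$ such that $\psi\to0$ at infinity and $d\eta-*d\psi$ decays exponentially in $\rho$. Convolution with the fundamental solution, which is homogeneous of degree $-2$, gives a pair $(\eta',\psi')$ with the same value of $d\eta-*d\psi$ and with the decay stated in (3). Then $\psi-\psi'$ is harmonic and tends to zero, so it vanishes. Hence $\eta-\eta'$ is exact, and a gauge transformation removes it. This proves (3).

By (3), the limit at $x_j^n$ has mass $\mu$ and charge $\gamma_j$, so $\gamma_j\ge0$ by (F2). If $\gamma_j=0$, this limit has zero energy. Since $|\F|\le C\rho^{-2}$, we would then have $u_{c_n}(x_j^n)\to0$, whereas $x_j^n$ lies in the core.
\end{proof}

Let $I$ have $k_i$ elements of colour $i$. By the lemma, the core of any monopole can be covered by disjoint balls of uniformly bounded radius, each enclosing a nonnegative charge. Placing these charges at the centres of the balls defines a \emph{position}
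\[
\pi(c)\in(\R^3)^I/W.
\]
We choose $\pi$ invariant under $T$ and equivariant under translations; it need not be continuous. For a clustered sequence, $\pi(c_n)$ is at bounded distance from $\sum\gamma_j[x_j^n]$. Nontrivial limits occur only near the centres. So if a sequence has nontrivial limits of total charge $\gamma$ at mutually diverging points, those points serve as its centres.

For $\xi\in\ft$, fix a smooth equivariant map $f_\xi:\mathfrak g\to\mathfrak g$ which equals $\xi$ near $\mu$ in $\ft$. The gauge transformation $\exp f_\xi(\Phi)$ realizes the action of $\exp\xi$. By Lemma \ref{lem:cluster}, $\nabla_cf_\xi(\Phi)$ decays exponentially in $\rho$. In particular the Killing fields of $T$ are bounded.

\section{Limits at infinity and the dilation}

\subsection{Cluster charts}
Fix a decomposition $\gamma=\gamma_1+\dots+\gamma_r$ into nonzero nonnegative charges, and mutually diverging points $x_j^n$. Put $\bM=\prod M_{\gamma_j}$.

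A \emph{system of charts} with these centres is a sequence of embeddings $\iota_n$ into $M_\gamma$, defined on open sets exhausting $\bM$, with two properties. First, the pulled back metrics converge locally uniformly to the product metric. Second:
\begin{itemize}
\item[$(*)$] if $w_n\to w=(w_j)$ in $T\bM$, then the pair consisting of a monopole and an element of $\ker D$ which represents $d\iota_n(w_n)$ converges, after translation by $-x_j^n$, to $w_j$ in $L^2_{\rm loc}$ modulo gauge.
\end{itemize}
Below, $o(1)$ denotes an error which tends to zero uniformly on compact subsets of $\bM$. All statements are understood after passing to a subsequence.

\begin{proposition}\label{prop:limit}
\begin{enumerate}
\item Systems of charts exist.
\item Two systems with the same centres satisfy $\iota_n'=\iota_n\circ h+o(1)$ for some $h\in T^r$.
\item Up to $o(1)$, the map $\iota_n$ is equivariant for the diagonal actions of $T$ and $\R^3$, and $\cs\circ\iota_n$ is a constant multiple of $\prod\cs_j$.
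\item There is $C=C(\gamma,\mu)$ such that, for $y$ in a compact set and $n$ large, $\pi(\iota_ny)$ is within $C$ of the union of the configurations $\pi(y_j)+x_j^n$. A sequence whose positions remain at bounded distance from $\sum\gamma_j[x_j^n]$ lies in the images of a compact set.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A base sequence.} Choose monopoles $c^j$ of charge $\gamma_j$. At radius $R$, cut off the difference between $c^j$ and the Dirac monopole. By Lemma \ref{lem:cluster}(3), the error in $\fB$ is $O(R^{-1/2})$ in $L^{6/5}\cap L^2$. On a fixed shell about $x_j^n$, the abelian monopole of Lemma \ref{lem:cluster}(3) converges in a suitable gauge to this Dirac monopole. Patch them together, let $R\to\infty$ slowly, and apply Lemma \ref{lem:charts}(1). We obtain monopoles $c_n$, and gauges on growing balls about the $x_j^n$ in which $c_n\to c^j$ in $H^1_{\rm loc}$. By bounded geometry, $(M_\gamma,c_n)$ has a smooth pointed limit $M_\infty$. We shall identify it with $\bM$.

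\emph{Strong convergence.} Say that $b_n\to(b^j)$ strongly if, for every $\epsilon>0$, there are smooth compactly supported sections within $\epsilon$ of the $b^j$ whose sum, transplanted to the balls, is eventually within $\epsilon$ of $b_n$. The norm is that of $H^1$ unless we specify another.

The operators $P_{c_n}$ take strong convergence in $L^{6/5}\cap L^2$ to strong convergence in $H^1$. This is clear for sections $D_{c^j}D_{c^j}^*\psi$ with $\psi\in C_c^\infty$, and a cutoff argument shows that these are dense in $\cE_{c^j}$. The general case follows from the uniform bound on $P_{c_n}$, because weak compactness gives $\limsup\|f\|_{\cE_{c_n}}\le\|f\|_{\cE_{c^j}}$ for compactly supported $f$. Hence the solutions of the contractions in Lemma \ref{lem:charts} converge strongly when their data do.

\emph{A map $F:\bM\to M_\infty$.} Let $y_j=[c^j+b^j]$, and let $\chi_R$ be a cutoff at scale $R$. Then
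\[
|\fB(c^j+\chi_Rb^j)|\le C\big(|d\chi_R||b^j|+\chi_R(1-\chi_R)|b^j|^2\big).
\]
This tends to zero in $L^{6/5}\cap L^2$, since $\|d\chi_R\|_3$ is bounded. Transplanting and correcting, we get monopoles $c_n+b_n$ with $b_n\to(b^j)$ strongly. By Lemma \ref{lem:charts}(3), two such sequences are at distance $o(1)$. The same is true if we change the representatives of the $y_j$, since compactly supported gauge transformations are dense in $\cG$. The set of $y$ for which $[c_n+b_n]$ stays at bounded distance from $c_n$ is open and closed, so it is all of $\bM$. Let $F(y)$ be the limit. One subsequence serves for all $y$, by the Lipschitz bound in Lemma \ref{lem:charts}(3).

\emph{The map $F$ is an isometry.} To compute $dF$ at $y$, we may take $y$ as the base point. For $u\in\bigoplus\ker D_{c^j}$, cut $u$ off at a slowly growing radius, transplant it, and apply $1-P_{c_n}D_{c_n}$. The result $u_n\in\ker D_{c_n}$ converges strongly to $u$. So $u\mapsto u_n$ is asymptotically isometric, and it is onto because the dimensions agree. Moreover $\kappa_{c_n}(u_n)\to(\kappa_{c^j}(u^j))$ strongly. In the charts of Lemma \ref{lem:charts}, $F$ is therefore a linear map which is isometric at the origin. Hence $F$ is a local isometry. It is onto, since $\bM$ is complete.

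Suppose that $F(y)=F(y')$. After a change of size $o(1)$, the two sequences are related by $g_n\in\cG$. Then $\|\nabla_{c_n}g_n\|_2$ is bounded, and so is $\|g_n-1\|_6$. The local limits of $g_n$ at the centres therefore belong to $\cG$, and they show that $y=y'$.

The embeddings which realize the convergence to $M_\infty$ satisfy $(*)$, because $u_n\to u$ strongly. This proves (1). They satisfy (3), because the generators $d_{c_n}f_\xi(\Phi_n)$ and the contractions of $\F_{c_n}$ converge strongly in $L^2$, by Lemma \ref{lem:cluster}.

\emph{Positions.} If the first assertion of (4) failed, we could choose points $y^l$ with discrepancy at least $l$, and indices $n_l$ growing as fast as we wish. We may assume that each sequence $y_j^l$ is clustered. By $(*)$, $\iota_{n_l}(y^l)$ then has the same limits at the combined centres. So the two positions are at bounded distance, a contradiction.

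For the second assertion, we may assume that the given sequence $c_n'$ is clustered with the same centres and charges as $c_n$. Lemma \ref{lem:cluster}(3) identifies the two bundles on the exterior region in such a way that $c_n'-c_n$ and its derivatives are $O(\rho^{-2})$. On the shells this identification converges. It extends over the balls with bounded derivatives, because $\pi_2(G)=0$. Thus, up to the action of $T$, we have $c_n'=c_n+b_n$ with $b_n$ strongly convergent, as required.

\emph{Uniqueness.} By the preceding paragraph, the maps $\iota_n^{-1}\iota_n'$ converge to an isometry $h$ of $\bM$. By $(*)$, their differentials move each tangent vector $w$ to within $o(1)$ of $T^rw$. On the open set of principal orbits, an element of $T^r$ is determined, modulo the kernel of the action, by the image of one point. There the differentials converge locally uniformly, and $h$ has the same $1$-jet at a point as an element of $T^r$. Two isometries with the same $1$-jet coincide. This proves (2), and with it (3) and (4) for every system.
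\end{proof}

It follows that two sequences in $M_\gamma$ are at bounded distance exactly when their positions are. The same holds for the induced map $\pi:Y_\gamma\to Z$.

\subsection{The dilation}
Rescaling $\R^3$ changes the mass of a monopole. We compensate by changing the mass without moving the cores.

\begin{proposition}\label{prop:dilation}
There is a bi-Lipschitz diffeomorphism $\cS$ of $M_\gamma$ such that $\pi\circ\cS$ is at bounded distance from $2\pi$. It is homotopic to the identity through maps which commute with $T$ and rescale translations. It can be defined simultaneously for all smaller charges, so that systems of charts $\iota_n$ and $\iota_n'$ centred at $x^n$ and $2x^n$ satisfy
\[
\cS\circ\iota_n=\iota_n'\circ h\circ(\cS\times\dots\times\cS)+o(1),\qquad h\in T^r.
\]
\end{proposition}

\begin{proof}
Put $f=f_\mu$ and $c^t=(A,\Phi+tf(\Phi))$. This configuration has mass $(1+t)\mu$ and charge $\gamma$. The error $\fB(c^t)=-t*\nabla_Af(\Phi)$ is uniformly $O(t)$ in $L^{6/5}\cap L^2$. For small $t$, Lemma \ref{lem:charts}(1) gives a monopole $c^t+b$ with $\|b\|_{H^1}=O(t)$. The construction commutes with gauge transformations and with translations.

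We estimate its derivative along a unit vector $(\eta,\psi)\in\ker D_c$. The variation of $\nabla_Af(\Phi)$ is
\[
[\eta,f(\Phi)]+\nabla_A(f'(\Phi)\psi),
\]
which is bounded in $L^2$ by \eqref{eq:garding}. On the exterior region, $[\eta,f(\Phi)]$ and $f'(\Phi)\psi$ are orthogonal to the centralizer of $\Phi$. The component of the variation in the centralizer is thus bounded by $|\psi|$ times an exponentially decaying function. So this component, and the part near the core, are bounded in $L^{6/5}$. The remaining component is bounded in $\dot H_c^*$, because $\operatorname{ad}\Phi$ is uniformly invertible on it. Hence the variation of $\fB(c^t)$ is $O(t)$ in $\cE_c$.

Equivariance gives $[f(\Phi),\xi]=f'(\Phi)[\Phi,\xi]$, so the norms defined by $c$ and $c^t$ are uniformly equivalent. Differentiating the fixed point equation now gives $\|\dot b\|_{H^1}=O(t)$. Also $d_{c^t+b}-d_c$ is $O(t)$ as a map $\dot H_c\to L^2$, so the projection orthogonal to the gauge orbit changes by $O(t)$. Our map therefore changes lengths by a factor $1+O(t)$.

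Compose it with the dilation of $\R^3$ by $1+t$, which restores the mass $\mu$ and multiplies the metric by a constant. The resulting map $\cS_t$ is a local diffeomorphism with uniform two-sided bounds on its derivative. By completeness it is a covering map. It is homotopic to $\cS_0=1$, so it is a diffeomorphism. Choose $N$ large and $t$ with $(1+t)^N=2$, and set $\cS=\cS_t^N$.

Along a clustered sequence, $\fB(c_n^t)$ converges strongly, and hence so does the correction. Also, if the difference of two sequences of monopoles converges strongly, so does the difference of their modifications $c^t$. Thus $\cS_t$ multiplies the centres by $1+t$, and it acts factor by factor in the identifications $F$ constructed above. Proposition \ref{prop:limit}(2) completes the proof.
\end{proof}

Lifting $\cS$ to $\R^4\times Y_\gamma$ and dividing by $\R^4$ gives a bi-Lipschitz diffeomorphism $\bar\cS$ of $Y_\gamma$. It commutes with $T_\gamma$ and doubles positions up to a bounded error.

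\section{Harmonic forms and the dual root system}

\subsection{The chain complex of the moduli space}
Fix a weight $q=\theta\gamma$, with $\theta\in\mathbb Q$. Choose a finite subgroup $\Gamma\subset T_\gamma$ which meets every component. Take a $\Gamma$-invariant cover of $Y_\gamma$ by small convex balls, with bounded multiplicity and positive Lebesgue number. Let $B$ be the $q$-isotypic part of the chain complex of its nerve. Through $\pi$, it is a controlled complex over $Z$.

The nerve is homotopy equivalent, by homotopies with bounded tracks, to a triangulation as in (F5). The cone of a simplicial approximation to this equivalence is locally acyclic, and hence contractible. Thus
\begin{equation}\label{eq:derham}
\dim\overline H_i(B)=\dim\cH^i(Y_\gamma)_q.
\end{equation}
The distinction between $q$ and $-q$ is immaterial, by complex conjugation. Uniformly Lipschitz maps and homotopies induce controlled chain maps and homotopies, by simplicial approximation after a fixed subdivision.

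\begin{proposition}\label{prop:ss}
The complex $B$ is self-similar.
\end{proposition}

\begin{proof}
Let the blocks of $a$ have charges $\gamma_1,\dots,\gamma_r$. Put
\[
\bY=\{y\in\bM:\textstyle\prod\cs_j(y_j)=1\}/\R^3,
\]
and let $\TT\subset T^r$ be the subgroup preserving $\prod\cs_j$. We identify elements of $\TT$ which act in the same way. The diagonal subgroup $T_\gamma$ meets every component of $\TT$. So $\TT$ acts on $H_*(\bY)_q$ by scalars which are roots of unity. This homology is finite dimensional by (F2), since a finite cover of $\bM$ is $U(1)\times\R^3\times\bY$.

The conditions defining a system of charts are expressed by convergence in a metric. By Proposition \ref{prop:limit}(1), we can therefore choose a chart $\iota_v$ for every far $v\in\Lambda_a$, so that these form a system along every sequence with $s(v)\to\infty$. Use the action of $T$ to make the constant in Proposition \ref{prop:limit}(3) equal to one. Then $\iota_v$ induces a map from a large part of $\bY$ to $Y_\gamma$, which is $\Gamma$-equivariant up to $o(1)$.

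The charts at neighbouring vertices differ, up to $o(1)$, by translations of the factors and an element of $\TT$. The components of these elements form a $\pi_0(\TT)$-valued cocycle on the far region, which is simply connected. After composing the $\iota_v$ with elements of $\TT$, we may assume that all transitions lie in the identity component $\TT^\circ$.

Each cycle $z$ of $\bY$ now gives a flat class $v\mapsto\iota_{v*}z$. By Proposition \ref{prop:limit}(4), every field of chains is carried by the images of one compact subset of $\bY$. So $\iota_v^{-1}$ gives an inverse on homology, and
\[
L^a_*(B)=A_a\otimes H_*(\bY)_q.
\]
This is (S1).

For (S2), take the chain maps induced by $\iota_{v'}\iota_v^{-1}$. They are uniformly controlled, by Proposition \ref{prop:limit}(4). The homotopies come from paths of bounded length in $\TT^\circ$ and in the translation group, whose Killing fields are bounded on $\bM$.

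For (S3), let $\Psi$ be induced by $\bar\cS^{-1}$. By Proposition \ref{prop:dilation}, $\iota_{2v}^{-1}\bar\cS\iota_v$ is homotopic on each compact set to an element of $\TT$. Hence $\Psi$ acts on $\sH^a$ by a root of unity.
\end{proof}

\subsection{Exchange of clusters}
Let $e(\gamma,q)$ be the Euler characteristic of the ordinary homology $H_*(Y_\gamma)_q$. We put $e(\gamma,q)=0$ if $q$ is not a weight.

\begin{lemma}\label{lem:char}
The hypothesis of Corollary \ref{cor:index} holds for $B$, and $t_r=r\,e(\gamma/r,q/r)$.
\end{lemma}

\begin{proof}
The phases $\cs_j$ make $\bY$ a bundle over the torus $\{z\in U(1)^r:\prod z_j=1\}$, with fibre homotopy equivalent to $\prod Y_{\gamma_j}$. The group $\TT$ acts transitively on the base, so the bundle becomes trivial on a finite cover. The characters of $\pi_0(\TT)$ have the form $(\theta'\gamma_1,\dots,\theta'\gamma_r)$, and such a character restricts to $q$ exactly when $\theta'\equiv\theta$ modulo $\Z$. Hence
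\begin{equation}\label{eq:kunneth}
H_*(\bY)_q\cong H_*(U(1)^{r-1})\otimes\bigotimes_jH_*(Y_{\gamma_j})_{\theta\gamma_j}.
\end{equation}

For $\sigma\in N_a$, both $\iota_{\sigma v}\circ\sigma$ and $\iota_v$ are charts centred at $v$. They differ by some $h\in\TT$. So $\sigma$ acts on $\sH^a$ by permuting the factors of $\bM$, up to the scalar by which $h$ acts. Its graded trace on the first factor of \eqref{eq:kunneth} is $\det(1-\sigma)$ on $\mathbb C^r/\mathbb C$. This is zero unless $\sigma$ is an $r$-cycle, and in that case it is $r$. The graded trace of an $r$-cycle on the remaining factors is $e(\gamma/r,q/r)$. It remains to show that, for an $r$-cycle, $h$ acts trivially on homology.

Put $\gamma'=\gamma/r$, and let $v$ be a large regular $r$-gon centred at the origin. Let $\rot_s$ denote rotation about its axis. We define $\iota_v$ using a nearest lattice point and translations of the factors. The charts
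\[
\rot_s\circ\,\iota_v\circ(\rot_{-s})^{\times r},\qquad0\le s\le2\pi/r,
\]
are centred at $\rot_sv$, respect the phases, and depend continuously on $s$. They therefore differ from our chosen charts by elements of $\TT^\circ$. Consequently, as the polygon grows, $\iota_v^{-1}\rot_{2\pi/r}\iota_v$ converges to $h\,\sigma^{-1}(\rot_{2\pi/r})^{\times r}$, with $h=(h_1,\dots,h_r)$ in the component we wish to determine.

Now take $r$-th powers. A full turn acts as $\exp(\pi\gamma)$ on $M_\gamma$ and as $\exp(\pi\gamma')$ on $M_{\gamma'}$. Thus, on $M_{\gamma'}$,
\[
h_1\cdots h_r\exp(\pi\gamma')=\exp(\pi\gamma),\qquad\text{that is,}\qquad h_1\cdots h_r=\rot_{2\pi(r-1)}.
\]
The element $h$ is joined in $\TT$ to $(h_1\cdots h_r,1,\dots,1)$. Rotating the first factor joins this to the identity through maps which preserve $\prod\cs_j$. So $h$ acts trivially on homology.
\end{proof}

\subsection{Localization to the root subgroups}

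\begin{lemma}\label{lem:local}
We have $e(\gamma,q)=1$ if $(\gamma,q)=(k\beta^\vee,n\beta)$ for a positive root $\beta$ and integers $k,n$. Otherwise $e(\gamma,q)=0$.
\end{lemma}

\begin{proof}
A framed monopole is fixed by a subtorus of $T$ exactly when it reduces to the centralizer of that subtorus. In particular there are only finitely many connected stabilizers. By the localization theorem, $Y_\gamma$ and the fixed set of the identity component $T_\gamma^\circ$ have the same $\Gamma$-equivariant Euler characteristic.

The roots which are trivial on $T_\gamma^\circ$ are those proportional to $\gamma$. If there are none, a fixed monopole is abelian. A smooth abelian monopole has charge zero, so the fixed set is empty.

Otherwise $\gamma=k\beta^\vee$, where $k$ is an integer because coroots are primitive in the coroot lattice. The fixed set in $M_\gamma$ is then the space $M_k$ of framed monopoles for the root subgroup of $\beta$. The torus acts on it through $\beta:T\to U(1)$ and the free circle action. So the finite group $\beta(T_\gamma)$ acts freely on the fixed set in $Y_\gamma$, with quotient $M_k/(\R^3\times U(1))$. By (F3), the equivariant Euler characteristic is the regular representation of $\beta(T_\gamma)$. Its characters are the restrictions of the weights $n\beta$. Since the character defined by $\gamma$ is itself an integer multiple of $\beta$, the result follows.
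\end{proof}

\subsection{Vanishing, and the end of the proof}

\begin{lemma}\label{lem:vanish}
$\cH^i(Y_\gamma)=0$ for $i\ne2|\gamma|-2$.
\end{lemma}

\begin{proof}
We follow \cite{Hi}. Let $X$ be the Killing field induced by a rotation field $w$ on $\R^3$. For suitable K\"ahler forms we have $\omega_3=d(\iota_X\omega_2)$. By (F4), it is enough to show that $X$ has at most linear growth.

Consider a clustered sequence. By Lemma \ref{lem:cluster}(3), $\F_c=\sum\F_j+O(\rho^{-3})$ on the exterior region, where $\F_j$ is the curvature of the Dirac monopole at $x_j$. The field $w-w(x_j)$ is a rotation about $x_j$. Its contraction with $\F_j$ is $d\xi_j$, where $\xi_j$ is the bounded $\ft$-valued function which describes the lift of this rotation to the Dirac bundle. Cut $\sum\xi_j$ off near the core to get a section $\xi$.

At infinity, $\xi$ agrees with the lift for the Dirac monopole of charge $\gamma$ up to $O(|x|^{-1})$. Thus $X$ is represented by $\iota_w\F_c-d_c\xi$. This section is $O\big((1+\max|x_j|)\rho^{-2}\big)$, so $|X|\le C(1+\max|x_j|)$. Finally, the position changes by a bounded amount along a path of length one. So $\max|x_j|$ grows at most linearly on $M_\gamma$, and hence on $Y_\gamma$, realized as the centred slice.
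\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:ss}, Theorem \ref{thm:hodge} and \eqref{eq:derham}, the space $\cH^*(Y_\gamma)_q$ is finite dimensional. By Lemma \ref{lem:vanish} it lies in the even degree $2|\gamma|-2$, so its dimension is its Euler characteristic. Corollary \ref{cor:index} and Lemma \ref{lem:char} give
\[
\dim\cH^{2|\gamma|-2}(Y_\gamma)_q=\sum_{r\mid\gamma}\operatorname{Mob}(r)\,e(\gamma/r,q/r).
\]
By Lemma \ref{lem:local}, every term vanishes unless $(\gamma,q)=(k\beta^\vee,n\beta)$. In that case the sum is $\sum_{r\mid\gcd(k,n)}\operatorname{Mob}(r)$. This is $1$ if $k$ and $n$ are coprime, and $0$ otherwise.
\end{proof}

\section{Epilogue}

We return to the four statements of the Introduction.

\smallskip
(1) The space $\cH^*(Y_\gamma)$ is finite dimensional and lies in the middle degree. \emph{Theorem \ref{thm:hodge}, Proposition \ref{prop:ss} and Lemma \ref{lem:vanish}.}

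\smallskip
(2) It vanishes unless $\gamma$ is a multiple of a positive coroot. \emph{Theorem \ref{thm:main}; the roots enter through Lemma \ref{lem:local}.}

\smallskip
(3) The neutral part is one-dimensional if $\gamma$ is a positive coroot, and zero otherwise. \emph{This is the case $n=0$ of Theorem \ref{thm:main}, which forces $k=1$.} For example, $E_8$ has exactly $120$ magnetic charges which carry a neutral harmonic form. The largest gives a form of degree $56$ on a manifold of dimension $112$.

\smallskip
(4) For $\gamma=k\beta^\vee$ there is one form for each electric charge $n\beta$ with $n$ prime to $k$. \emph{Theorem \ref{thm:main}; coprimality enters through Corollary \ref{cor:index} and Lemma \ref{lem:char}.} Here $n$ is taken modulo $k\ell$, where $\ell=\frac12\langle\beta^\vee,\beta^\vee\rangle\in\{1,2,3\}$. The total dimension of $\cH^*(Y_{k\beta^\vee})$ is therefore $\ell\,\varphi(k)$, with $\varphi$ Euler's function.

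\smallskip
Regularity of the mass is used throughout Sections 4 and 5, and we make no claim about non-maximal symmetry breaking.

\begin{thebibliography}{99}
\bibitem{ALMP} P. Albin, E. Leichtnam, R. Mazzeo, P. Piazza, \emph{The signature package on Witt spaces}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{AH} M. Atiyah, N. Hitchin, \emph{The geometry and dynamics of magnetic monopoles}, Princeton University Press, 1988.
\bibitem{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{Bi} R. Bielawski, \emph{Monopoles and clusters}, Comm. Math. Phys. 284 (2008).
\bibitem{Bo} B. Bowditch, \emph{Bilipschitz triangulations of riemannian manifolds}, preprint, University of Warwick; see also O. Attie, \emph{Quasi-isometry classification of some manifolds of bounded geometry}, Math. Z. 216 (1994).
\bibitem{Do} J. Dodziuk, \emph{Sobolev spaces of differential forms and de Rham--Hodge isomorphism}, J. Differential Geom. 16 (1981).
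\bibitem{FM} M. Finkelberg, I. Mirkovi\'c, \emph{Semi-infinite flags I}, Amer. Math. Soc. Transl. Ser. 2, 194 (1999).
\bibitem{FR} D. Finkelstein, J. Rubinstein, \emph{Connection between spin, statistics, and kinks}, J. Math. Phys. 9 (1968).
\bibitem{FKS} K. Fritzsch, C. Kottke, M. Singer, \emph{Monopoles and the Sen conjecture: Part I}, arXiv:1811.00601.
\bibitem{GL} J. Gauntlett, D. Lowe, \emph{Dyons and S-duality in $N=4$ supersymmetric gauge theory}, Nuclear Phys. B 472 (1996).
\bibitem{Gi} G. Gibbons, \emph{The Sen conjecture for fundamental monopoles of distinct type}, Phys. Lett. B 382 (1996).
\bibitem{GKS} V. Gol'dshtein, V. Kuz'minov, I. Shvedov, \emph{The de Rham isomorphism of the $L_p$-cohomology of noncompact Riemannian manifolds}, Siberian Math. J. 29 (1988).
\bibitem{HHM} T. Hausel, E. Hunsicker, R. Mazzeo, \emph{Hodge cohomology of gravitational instantons}, Duke Math. J. 122 (2004).
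\bibitem{HR} N. Higson, J. Roe, \emph{Mapping surgery to analysis II: Geometric signatures}, K-Theory 33 (2004).
\bibitem{Hi} N. Hitchin, \emph{$L^2$-cohomology of hyperk\"ahler quotients}, Comm. Math. Phys. 211 (2000).
\bibitem{Ja} S. Jarvis, \emph{Euclidean monopoles and rational maps}, and \emph{Construction of Euclidean monopoles}, Proc. London Math. Soc. 77 (1998).
\bibitem{KR} C. Kottke, F. Rochon, \emph{$L^2$-cohomology of quasi-fibered boundary metrics}, arXiv:2103.16655.
\bibitem{LWY} K. Lee, E. Weinberg, P. Yi, \emph{Electromagnetic duality and $SU(3)$ monopoles}, Phys. Lett. B 376 (1996).
\bibitem{Me} J. Mendizabal, \emph{A hyper-K\"ahler metric on the moduli spaces of monopoles with arbitrary symmetry breaking}, Ann. Global Anal. Geom. (2024).
\bibitem{MO} C. Montonen, D. Olive, \emph{Magnetic monopoles as gauge particles?}, Phys. Lett. B 72 (1977).
\bibitem{MRV} G. Moore, A. Royston, D. Van den Bleeken, \emph{$L^2$-kernels of Dirac-type operators on monopole moduli spaces}, arXiv:1512.08923.
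\bibitem{Ri} C. M. Ringel, \emph{Representations of $K$-species and bimodules}, J. Algebra 41 (1976).
\bibitem{SS} G. Segal, A. Selby, \emph{The cohomology of the space of magnetic monopoles}, Comm. Math. Phys. 177 (1996).
\bibitem{Sen} A. Sen, \emph{Dyon-monopole bound states, self-dual harmonic forms on the multi-monopole moduli space, and $SL(2,\Z)$ invariance in string theory}, Phys. Lett. B 329 (1994).
\bibitem{SY} M. Stern, P. Yi, \emph{Counting Yang--Mills dyons with index theorems}, Phys. Rev. D 62 (2000).
\bibitem{Ta} C. H. Taubes, \emph{The existence of multi-monopole solutions to the non-abelian, Yang--Mills--Higgs equations for arbitrary simple gauge groups}, Comm. Math. Phys. 80 (1981); \emph{Min-max theory for the Yang--Mills--Higgs equations}, ibid. 97 (1985).
\bibitem{We} E. Weinberg, \emph{Fundamental monopoles and multimonopole solutions for arbitrary simple gauge groups}, Nuclear Phys. B 167 (1980).
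\end{thebibliography}

\end{document}
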